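# Entropic Selection in Monge's Problem for Overlapping Marginals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Optimal plans for the distance cost on $\mathbb R^d$ are usually not unique. The entropic selection problem asks whether the entropically regularized plans converge as the regularization $\varepsilon$ vanishes. For $d\ge2$, convergence was known for non-overlapping marginals. We prove it for all marginals with finite entropy and finite first moment, and we identify the limit. We also show that the regularized plan is optimal up to $O(\varepsilon)$, and we determine exactly when the optimal value has a second-order expansion around $\frac{d-1}{2}\varepsilon\log\frac1\varepsilon$. The local analysis is carried out only on subcouplings that live on regular bundles of transport rays, and the marginal constraints are restored by a separate completion.

## 1 Introduction

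Monge's transport cost between probability measures $\mu$ and $\nu$ on $\mathbb R^d$ is
$$
{\rm OT}(\mu,\nu):=\min_{\pi\in\Pi(\mu,\nu)}\int|x-y|\,d\pi(x,y),\tag{1.1}
$$
where $\Pi(\mu,\nu)$ denotes the set of couplings. Its entropic regularization is
$$
{\rm EOT}_\varepsilon(\mu,\nu):=\min_{\pi\in\Pi(\mu,\nu)}\Big\{\int|x-y|\,d\pi(x,y)+\varepsilon\,{\rm KL}(\pi|\mu\otimes\nu)\Big\}.\tag{1.2}
$$
Problem (1.2) has a unique minimizer $\pi_\varepsilon$, and every weak cluster point as $\varepsilon\to0$ solves (1.1); see [5, 11]. This would give convergence if (1.1) had a single solution. However, optimality in (1.1) only prescribes the segments along which mass travels, called transport rays. Every coupling that moves mass forward along these rays is optimal.

The *entropic selection problem* asks whether $\pi_\varepsilon$ nevertheless converges, and to which plan [1, 8, 11, 16]. Nutz and Zhong [16] recently solved it for non-overlapping marginals. To our knowledge, it has remained open for overlapping marginals in every dimension $d\ge2$.

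Overlap changes the problem in substance. Mass can stay in place, and displacements of all lengths between $\varepsilon$ and $1$ can coexist. The rescaled value may then diverge, so that no finite limiting functional is available to select a plan.

**Contributions.** Let $d\ge2$, and let $\mu,\nu$ have finite entropy and finite first moment. No condition is placed on the supports, on the regularity of the densities, or on the rays. We prove three results.

1. The plans $\pi_\varepsilon$ converge. On each stretch of a ray that carries positive flux, the limit has a density of the form $a(x)b(y)|x-y|^{(d-1)/2}$ on forward pairs. Everywhere else it is the identity (Theorem 2.2).
2. The transport cost of $\pi_\varepsilon$ exceeds ${\rm OT}(\mu,\nu)$ by $O(\varepsilon)$, with no logarithmic factor (Theorem 2.3).
3. The quantity
$$
\mathcal F_\varepsilon:=\frac{{\rm EOT}_\varepsilon(\mu,\nu)-{\rm OT}(\mu,\nu)}{\varepsilon}+\frac{d-1}2\log(2\pi\varepsilon)\tag{1.3}
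$$
converges to an explicit finite constant if $\log|x-y|$ is integrable under some optimal plan. Otherwise it tends to $+\infty$ (Theorem 2.4).

The first two results hold in both cases of this dichotomy.

Our proof of Theorem 2.4 uses an idea of Cardoso-Perelló, González-Sanz and Nutz [4], who treat the quadratic cost. They require the local profile to define only a *subcoupling*, and they supply the missing marginal mass by a rough completion that is cheap because its mass is small. For the expansion, we adapt their construction to transport rays. For selection, a similar separation appears when we compare $\pi_\varepsilon$ with a microscopic shift of itself. The completion is then tested only against bounded functions, so no finite limiting energy is needed.

**Relation to previous results.** For finitely supported marginals, the limit is the optimal plan of minimal relative entropy [7]. On the line, Di Marino and Louet [8] proved selection by $\Gamma$-convergence when the limiting functional is finite. Our condition (A3) below is modeled on their logarithmic finiteness criterion. Ley [12] obtained further one-dimensional results by studying product structures on ordered pairs, which go back to Kellerer [10].

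For $d\ge2$, Aryan and Ghosal [1] described limit plans by an entropy minimization on each ray, under additional assumptions on the marginals. The closest work is [16], which proves convergence and a second-order expansion for non-overlapping marginals. The ray-wise form of the limit and the role of transversal Gaussian fluctuations are due to these two papers. Our contribution is to prove selection and the expansion without separation or regularity.

For smooth non-degenerate costs, convergence rates are given in [6], $O(\varepsilon)$ bounds on the suboptimality in [13], and a $\Gamma$-expansion in [14]. The distance cost is degenerate along rays and singular on the diagonal, so those results do not apply. We also use the block approximations of [5, 9], the Minty-type argument of [6], and the cyclical invariance of $\pi_\varepsilon$ emphasized in [2].

**Organization of the paper.** Section 2 contains the statements and an outline of the argument. The $O(\varepsilon)$ bound is proved in Section 3, selection in Section 4, and the expansion in Section 5. Two deferred proofs are given in Section 6.

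## 2 Main results

### 2.1 General notation

Throughout, $d\ge2$, $\varepsilon\in(0,1]$, and
$$n:=d-1,\qquad h:=\sqrt\varepsilon .$$
The letter $C$ denotes a constant depending only on $d$ unless we say otherwise. For finite measures, ${\rm KL}(\alpha|\beta)=\int\log\frac{d\alpha}{d\beta}\,d\alpha$. We write $(\varphi\oplus\psi)(x,y)=\varphi(x)+\psi(y)$.

Let $m,m'$ be finite measures of equal mass. A *subcoupling* of $(m,m')$ is a measure whose marginals are dominated by $m$ and $m'$. Its *defect* is the missing mass.

If couplings with fixed marginals converge weakly, then so do their restrictions to any product of two Borel sets. This follows by approximating the two indicators in $L^1$ by continuous functions.

### 2.2 Assumptions

All results use the following two conditions.

**(A1)** The measures $\mu,\nu$ have finite first moments and Lebesgue densities $f,g$.

**(A2)** $\int f\log_+f\,dx+\int g\log_+g\,dx<\infty$.

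A third condition enters only in Theorem 2.4.

**(A3)** Some optimal plan $\pi$ for (1.1) satisfies $\int\log_+\frac1{|x-y|}\,d\pi<\infty$.

### 2.3 Results

Fix a $1$-Lipschitz function $u$ with ${\rm OT}(\mu,\nu)=\int u\,d(\nu-\mu)$, and set
$$D(x,y):=|x-y|-u(y)+u(x)\ge0 .$$
A coupling is optimal if and only if it is concentrated on $\{D=0\}$.

A *ray* is a maximal relatively open segment, possibly unbounded, along which $u$ increases at unit speed. We parametrize each ray by the value of $u$, and we let $\mathcal T$ be the union of all rays.

The following facts are classical [3, 17] and are rederived in Section 6. Rays are pairwise disjoint, and their endpoints form a Lebesgue null set. If $D(x,y)=0$ and one of $x,y$ lies on a ray, then the other lies in the closure of that ray.

Thus an optimal plan keeps almost every point of $\mathcal T$ on its ray and fixes almost every other point. Consequently,
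$$\mu|_{\mathcal T}=\int\mu_R\,\theta(dR),\qquad\nu|_{\mathcal T}=\int\nu_R\,\theta(dR)$$
with the same measure $\theta$ on the set of rays. By Lemma 4.1, the probability measures $\mu_R,\nu_R$ have densities $f_R,g_R$ with respect to arclength.

**Definition 2.1.** Let $m,m'$ be absolutely continuous finite measures of equal mass on $\mathbb R$ such that $H(r):=(m-m')((-\infty,r))\ge0$ for all $r$. A coupling $\gamma\in\Pi(m,m')$ is *canonical* if there are Borel functions $a,b:\mathbb R\to(0,\infty)$ with
$$
\gamma=({\rm id},{\rm id})_\#\big(m|_{\{H=0\}}\big)+\sum_L\mathbf 1_{L\times L}\,a(s)\,b(t)\,(t-s)_+^{n/2}\,m(ds)\,m'(dt),
$$
where $L$ ranges over the connected components of $\{H>0\}$.

**Theorem 2.2 (Selection).** *Let (A1) and (A2) hold. For $\theta$-a.e. ray $R$, the pair $(\mu_R,\nu_R)$ has a unique canonical coupling $\gamma_R$. As $\varepsilon\to0$,*
$$\pi_\varepsilon\longrightarrow\pi^*:=({\rm id},{\rm id})_\#\big(\mu|_{\mathcal T^c}\big)+\int\gamma_R\,\theta(dR)\qquad\text{weakly.}$$

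**Theorem 2.3 (Suboptimality).** *Let (A1) and (A2) hold. Then*
$$\int|x-y|\,d\pi_\varepsilon-{\rm OT}(\mu,\nu)\le C\varepsilon\Big(1+\int f\log_+f+\int g\log_+g+\int\log(1+|x|)\,d(\mu+\nu)\Big).$$

**Theorem 2.4 (Expansion).** *Let (A1) and (A2) hold. If (A3) fails, then $\mathcal F_\varepsilon\to+\infty$. If (A3) holds, then $\gamma_R$ has a Lebesgue density $q_R$ for $\theta$-a.e. $R$, and*
$$\lim_{\varepsilon\to0}\mathcal F_\varepsilon=\int\log\Theta\,d\pi^*\in\mathbb R,\qquad\Theta(x,y):=\frac{q_R(x,y)}{|x-y|^{n/2}\sqrt{f(x)f_R(x)\,g(y)g_R(y)}},$$
*where $R$ is the ray containing $x$ and $y$.*

**Remark 2.5.** (i) Let $\mu=\mathcal N(0,I)$ and $\nu=\mathcal N(v,I)$ with $v\ne0$. The rays are the lines parallel to $v$, and $H>0$ everywhere on each of them. Hence $\pi^*$ leaves no mass in place, although some optimal plans fix all of $\mu\wedge\nu$. The overlapping case therefore cannot be reduced to the disjoint one by cancelling common mass.

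(ii) We make no claim for singular marginals or marginals of infinite entropy. The proof of Theorem 2.2 uses (A2) only through Theorem 2.3.

### 2.4 Proof idea

Label nearby rays by $\xi\in\mathbb R^n$. If $x$ and $y$ have coordinates $(\xi,s)$ and $(\xi+h\eta,t)$ with $s<t$, then
$$D(x,y)/\varepsilon\approx\tfrac12\langle\eta,\Sigma(s,t)^{-1}\eta\rangle$$
for a matrix $\Sigma(s,t)$ that is additive in $(s,t)$. Theorem 2.3 shows that $\pi_\varepsilon$ lives at this scale.

The main difficulty is that the Schrödinger potentials might oscillate from one ray to the next. To exclude this, we restrict $\pi_\varepsilon$ to a regular bundle of rays and shift both labels by $h\tau$. After trimming, the original and shifted measures are subcouplings of the same marginals with small defects, and their ratio is a function of $x$ times a function of $y$. Completing both to couplings forces this ratio to be close to one.

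Blow-up limits are therefore invariant under shifts. An invariant measure of product form has a Gaussian profile, and integrating this profile produces the factor $(t-s)^{n/2}$.

For Theorem 2.4, we place the Gaussian profile on a regular part of $\pi^*$, symmetrically in the two labels. The unused marginals are then exactly those of a small measure on $\{D=0\}$, and we couple them by quantization.

## 3 Suboptimality

Let $k(x,y):=e^{-|x-y|/\varepsilon}$. By [15, Theorem 4.2], the density of $\pi_\varepsilon$ with respect to $\mu\otimes\nu$ is
$$
\rho(x,y)=\frac{k(x,y)}{V(x)U(y)},\qquad V(x)=\int\frac{k(x,y)}{U(y)}\,\nu(dy),\qquad U(y)=\int\frac{k(x,y)}{V(x)}\,\mu(dx).\tag{3.1}
$$
These formulas define $U,V$ on all of $\mathbb R^d$, and both $\varepsilon\log U$ and $\varepsilon\log V$ are $1$-Lipschitz. In this section, $(X,Y)$ has law $\pi_\varepsilon$. We write
$$\Delta(x,z,y):=|x-z|+|z-y|-|x-y|,\qquad\chi(z):=c_d(1+|z|)^{-d-1},$$
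where $c_d$ makes $\chi$ a probability density.

### 3.1 Auxiliary lemmas

**Lemma 3.1.** *We have*
$$\mathbb E\log_+\big(\rho(X,Y)\,\varepsilon^{n/2}|X-Y|^{(d+1)/2}\big)\le C\big(1+\mathbb E\log(1+|X|+|Y|)\big).$$

*Proof.* By (3.1), $U(z)V(z)=\mathbb E\,e^{-\Delta(X,z,Y)/\varepsilon}$. The Lipschitz bounds give $\rho(x,y)U(z)V(z)\le e^{\Delta(x,z,y)/\varepsilon}$. Hence
$$\mathbb E\big[\rho(X,Y)\,e^{-2\Delta(X,z,Y)/\varepsilon}\big]\le1\qquad\text{for every }z.$$
We integrate this against $\chi(z)\,dz$. The ellipsoid $\{z:\Delta(x,z,y)\le\varepsilon\}$ has volume at least $C^{-1}\varepsilon^{n/2}|x-y|^{(d+1)/2}$, and $|z|\le1+|x|+|y|$ on it. Thus
$$\mathbb E\big[\rho(X,Y)\,\varepsilon^{n/2}|X-Y|^{(d+1)/2}(2+|X|+|Y|)^{-d-1}\big]\le C,$$
and the claim follows from $\log_+t\le t$. ∎

For $z\neq0$ we write $\hat z=z/|z|$.

**Lemma 3.2.** *Let $Z,Z'$ be independent integrable random vectors with a common density $p$. Set*
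$$W:=\mathbb E\big[|Z|(1-\hat Z\cdot\hat Z')\big],\qquad\Xi(z):=-\log\mathbb E\,e^{-\Delta(0,z,Z')}.$$
*Then*
$$\mathbb E\,\Xi(Z)\le C\Big(1+\log(1+W)+\mathbb E\log_+\big(p(Z)|Z|^{(d+1)/2}\big)\Big).$$

*Proof.* Write $\mathbb E\hat Z=(1-1/\ell)e$ with $|e|=1$ and $1\le\ell<\infty$. Then $\mathbb E(1-\hat Z\cdot e)=1/\ell$ and $\mathbb E|Z|\le W\ell$.

Fix $M\ge2$. The spherical cap $S=\{\omega:1-\omega\cdot e\le M/\ell\}$ has area $|S|\le C(M/\ell)^{n/2}$. Let
$$\mathcal B:=\{z:\ \hat z\in S,\ |z|\le M\ell,\ p(z)|z|^{(d+1)/2}\le M\}.$$
By Markov's inequality,
$$\mathbb P(Z\notin\mathcal B)\le\frac1M+\min\Big(1,\frac WM\Big)+\mathbb P\big(p(Z)|Z|^{(d+1)/2}>M\big).\tag{3.2}$$

Put $\delta=M^{-2d-2}$, and partition $S$ into $N\le M^C$ pieces $S_j$ of diameter at most $\sqrt{\delta/\ell}/M$. If $z,z'\in\mathcal B$ have directions in the same piece and $|z'|\ge|z|+\delta\ell$, then
$$\Delta(0,z,z')=\frac{|z||z'||\hat z-\hat z'|^2}{|z-z'|+|z'|-|z|}\le\frac12.\tag{3.3}$$

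Let $\sigma_j$ be the law of $|Z|$ restricted to the event $\{Z\in\mathcal B,\ \hat Z\in S_j\}$. Its density at $r$ is at most
$$M|S_j|\,r^{(d-3)/2}\,\mathbf 1_{r\le M\ell}\le M|S_j|(M\ell)^{(d-2)/2}r^{-1/2}.$$
An interval of length $\delta\ell$ therefore has $\sigma_j$-mass at most $a_j:=2M|S_j|(M\ell)^{(d-2)/2}\sqrt{\delta\ell}$. Moreover, $\sum_ja_j\le CM^d\sqrt\delta=C/M$.

The radii $r$ with $\sigma_j([r+\delta\ell,\infty))\le1/(NM)$ form a half-line of $\sigma_j$-mass at most $a_j+1/(NM)$. If $z\in\mathcal B$ has direction in $S_j$ and $|z|$ lies outside this half-line, then (3.3) gives $\Xi(z)\le\frac12+\log(NM)\le C\log M$. Summing over $j$,
$$\mathbb P\big(\Xi(Z)>C\log M\big)\le C/M+\mathbb P(Z\notin\mathcal B).$$
Insert (3.2) and integrate against $dM/M$ over $[2,\infty)$. ∎

### 3.2 Proof of Theorem 2.3

Since $\varepsilon\log V$ is $1$-Lipschitz, weak duality gives
$$\mathbb E|X-Y|-{\rm OT}(\mu,\nu)\le\varepsilon\,\mathbb E\,\mathcal D(X,Y),\qquad\mathcal D(x,y):=\log\frac{V(x)}{k(x,y)V(y)}.$$
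Let $P_x(dy):=\rho(x,y)\nu(dy)$, which is a probability measure for every $x$. By (3.1),
$$e^{-\mathcal D(x,y)}=\int e^{-\Delta(x,y,y')/\varepsilon}\,P_x(dy').\tag{3.4}$$

For $j\ge0$, let $B_j=\{y:2^j\le1+|y|<2^{j+1}\}$, omitting the $\nu$-null shells. Let $\iota$ be the random index with $Y\in B_\iota$. We apply Lemma 3.2 to $Z=(Y'-x)/\varepsilon$, where $Y'$ has law $P_x(\cdot\,|B_j)$, and we call the resulting constant $W_j(x)$.

The density $p$ of $Z$ satisfies
$$p(Z)|Z|^{(d+1)/2}=\frac{g(Y')\,\rho(x,Y')\,\varepsilon^{n/2}|x-Y'|^{(d+1)/2}}{P_x(B_j)}.$$
For $y\in B_j$, we restrict the integral in (3.4) to $B_j$. This yields
$$
\begin{aligned}
\mathbb E\,\mathcal D(X,Y)\le C\Big(1&+\mathbb E\log\frac1{P_X(B_\iota)}+\mathbb E\log\big(1+W_\iota(X)\big)+\mathbb E\log_+g(Y)\\
&+\mathbb E\log_+\big(\rho(X,Y)\,\varepsilon^{n/2}|X-Y|^{(d+1)/2}\big)\Big).
\end{aligned}
$$
Lemma 3.1 bounds the last term. Gibbs' inequality with the weights $2^{-j-1}$ bounds the first expectation by $(1+\mathbb E\iota)\log2$, and $\iota\le\log_2(1+|Y|)$.

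It remains to bound the term with $W_\iota$. The barycenter $b_j(x):=\int y\,P_x(dy|B_j)$ is $C^1$ and satisfies $|b_j|\le2^{j+1}$. Since $\nabla_x\log k(x,y)=\varepsilon^{-1}(y-x)/|y-x|$, differentiation under the integral gives
$$\operatorname{div}b_j(x)=\mathbb E|Z|-\mathbb EZ\cdot\mathbb E\hat Z=W_j(x).$$
Integrating by parts, $\int W_j\chi=-\int b_j\cdot\nabla\chi\le C2^j$. Thus $W^*:=\sum_j4^{-j}W_j$ satisfies $\int W^*\chi\le C$. By Jensen's inequality,
$$\mathbb E\log\big(1+W_\iota(X)\big)\le\mathbb E\iota\,\log4+\int f\log\frac f\chi+\log\int(1+W^*)\chi .$$
Each of these terms is bounded as claimed. ∎

## 4 Selection

### 4.1 Auxiliary lemmas

We first introduce coordinates along the rays. The proof of the following lemma is in Section 6.

**Lemma 4.1 (Charts).** *Up to a null set, $\mathcal T$ is a countable disjoint union of Borel sets $E$, called charts, of the following form. There are a compact set $A\subset\mathbb R^n$, a relatively open set $\Omega=\{(\xi,t):\xi\in A,\ t\in I_\xi\}$ in $A\times\mathbb R$, and a locally Lipschitz bijection $\Phi:\Omega\to E$. The map $t\mapsto\Phi(\xi,t)$ parametrizes a ray, with $u(\Phi(\xi,t))=t$.*

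*For $z=(\xi,s)$ and $z'=(\xi',t)$ in $\Omega$, write $D(z,z')=D(\Phi(z),\Phi(z'))$ and*
$$\Gamma(z,z'):=|\Phi(z)-\Phi(z')|^2-(t-s)^2=D\,\big(D+2(t-s)\big).$$
*There are continuous symmetric matrices $P(\xi,s,t)$, positive definite for $s,t\in I_\xi$, with the following properties.*

*(i) For each compact $K\subset\Omega$, we have $\Gamma\ge c_K|\xi'-\xi|^2$ on $K\times K$ for some $c_K>0$. Uniformly on $K\times K$ as $\xi'-\xi\to0$,*
$$\Gamma(z,z')=(1+o(1))\,\big\langle\xi'-\xi,\,P(\xi,s,t)(\xi'-\xi)\big\rangle.$$

*(ii) The matrices $\Sigma(\xi,s,t):=(t-s)P(\xi,s,t)^{-1}$ satisfy*
$$\Sigma(\xi,s,t)=\Sigma(\xi,s,r)+\Sigma(\xi,r,t),\qquad\det\Sigma(\xi,s,t)=\frac{(t-s)^n}{J(\xi,s)J(\xi,t)},$$
*where $J>0$ is the Jacobian of $\Phi$.*

The next lemma shows that, for bounded test functions, completing a subcoupling costs only its defect. Set
$$\Upsilon(a,b):=(\tanh a+\tanh b)(e^{a+b}-1).$$
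This function is nonnegative and vanishes only if $a+b=0$. For all $\kappa,L>0$,
$$\Upsilon(a,b)\ge c(\kappa,L)>0\qquad\text{whenever }a\le L,\ b\le L,\ |a+b|\ge\kappa.\tag{4.1}$$
Indeed, the interval between $a$ and $-b$ then has length at least $\kappa$ and meets $[-L,L]$.

**Lemma 4.2 (Completion).** *Let $\sigma,\sigma'$ be subcouplings of the same pair of measures, with defects $\delta,\delta'$. If $\sigma'=e^{\varphi\oplus\psi}\sigma$ for real-valued Borel functions $\varphi,\psi$, then*
$$\int\Upsilon(\varphi(z),\psi(z'))\,d\sigma(z,z')\le2(\delta+\delta').$$

*Proof.* Complete each subcoupling to a coupling by adding the product of its two missing marginals, divided by its defect. The function $\tanh\varphi\oplus\tanh\psi$ has the same integral under both couplings and is bounded by $2$. Its integral against $\sigma'-\sigma$ is therefore at most $2(\delta+\delta')$. ∎

Canonical couplings can be recognized from local information. The proof is in Section 6.

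**Lemma 4.3.** *There is at most one canonical coupling of $(m,m')$. A coupling $\gamma$ concentrated on $\{s\le t\}$ is canonical if both of the following hold.*

*(a) For each $r$, the restriction of $(t-s)^{-n/2}\gamma$ to $\{s<r<t\}$ is a product measure.*

*(b) $\gamma(\{s=t,\ H(s)>0\})=0$.*

We now fix a chart. By the area formula, $\mu|_E$ and $\nu|_E$ have densities $F=(f\circ\Phi)J$ and $G=(g\circ\Phi)J$ in its coordinates. We extend $F$ and $G$ by zero outside $\Omega$.

Let $\hat\pi_\varepsilon$ be $\pi_\varepsilon|_{E\times E}$ in these coordinates. By (3.1), its Lebesgue density has the form
$$p_\varepsilon(z,z')=\alpha_\varepsilon(z)\,\beta_\varepsilon(z')\,e^{-D(z,z')/\varepsilon},\tag{4.2}$$
where $\alpha_\varepsilon$ and $\beta_\varepsilon$ are positive exactly where $F$ and $G$ are. Set $N_\varepsilon:=D/\varepsilon+|\xi'-\xi|/h$.

**Lemma 4.4.** *The measure $\hat\pi_\varepsilon$ is a subcoupling of $(F,G)$ whose defect tends to zero. Moreover,*
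$$\lim_{M\to\infty}\limsup_{\varepsilon\to0}\hat\pi_\varepsilon(N_\varepsilon>M)=0.$$

*Proof.* Every optimal plan gives zero mass to $E\times E^c$ and to $E^c\times E$. Hence $\mu(E)=\nu(E)$. As cluster points of $\pi_\varepsilon$ are optimal, we also get $\pi_\varepsilon(E\times E^c)\to0$.

Theorem 2.3 says that $\int D\,d\pi_\varepsilon=O(\varepsilon)$, so $D/\varepsilon$ is tight. For compact $K\subset\Omega$, Lemma 4.1(i) gives $|\xi'-\xi|^2\le C_KD$ on $K\times K$. Finally, the mass outside $K\times K$ is at most $\int_{K^c}(F+G)$, which is small for large $K$. ∎

### 4.2 Invariance under microscopic shifts

**Proposition 4.5.** *Let $\tau\in\mathbb R^n$, $\delta_0>0$ and $T(\xi,s):=(\xi+h\tau,s)$. Then*
$$\int_{\{t-s\ge\delta_0\}}\big|p_\varepsilon(Tz,Tz')-p_\varepsilon(z,z')\big|\,dz\,dz'\longrightarrow0 .$$

*Proof.* Let $\hat\pi_\varepsilon^\tau$ have density $p_\varepsilon(Tz,Tz')$. Put $\varphi=\log(\alpha_\varepsilon\circ T/\alpha_\varepsilon)$ where both terms are positive, and $\varphi=0$ elsewhere. Define $\psi$ from $\beta_\varepsilon$ in the same way.

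For $\delta\in(0,1)$, let $\mathcal G_\tau$ be the set of $(z,z')$ for which $F(z),F(Tz),G(z'),G(Tz')$ are positive and the three numbers
$$\log\frac{F(Tz)}{F(z)},\qquad\log\frac{G(Tz')}{G(z')},\qquad\mathcal R:=\frac{D(z,z')-D(Tz,Tz')}\varepsilon$$
lie in $[-\delta,\delta]$. On this set, (4.2) gives
$$\hat\pi^\tau_\varepsilon=e^{\varphi\oplus\psi+\mathcal R}\,\hat\pi_\varepsilon.\tag{4.3}$$

*Step 1: the set $\mathcal G_\tau$ carries almost all the mass.* Translations are continuous in $L^1$. Hence the conditions on $F$ and $G$ fail only on a set of vanishing $\hat\pi_\varepsilon$-mass.

Next, fix a compact $K\subset\Omega$ and $M<\infty$. Consider $(z,z')\in K\times K$ with $N_\varepsilon\le M$ and $Tz,Tz'\in\Omega$. For small $\varepsilon$, all four points lie in a fixed compact subset of $\Omega$. Lemma 4.1(i) and the continuity of $P$ give $\Gamma(Tz,Tz')=(1+o(1))\Gamma(z,z')$ uniformly.

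For fixed $s,t$, the quantity $D=\sqrt{(t-s)^2+\Gamma}-(t-s)$ is a nonnegative, nondecreasing and concave function of $\Gamma\ge0$. Therefore $D(Tz,Tz')=(1+o(1))D(z,z')$, and $|\mathcal R|\le o(1)M$. This estimate includes pairs arbitrarily close to the diagonal.

By Lemma 4.4, we conclude that $\hat\pi_\varepsilon(\mathcal G_\tau^c)\to0$. A change of variables then gives $\hat\pi^\tau_\varepsilon(\mathcal G_\tau^c)=\hat\pi_\varepsilon(\mathcal G_{-\tau}^c)\to0$.

*Step 2: two subcouplings.* Let
$$\sigma:=e^{-2\delta}\,\mathbf 1_{\mathcal G_\tau}\hat\pi_\varepsilon,\qquad\sigma':=e^{\varphi\oplus\psi}\sigma .$$
By (4.3),
$$e^{-3\delta}\,\mathbf 1_{\mathcal G_\tau}\hat\pi^\tau_\varepsilon\le\sigma'\le e^{-\delta}\,\mathbf 1_{\mathcal G_\tau}\hat\pi^\tau_\varepsilon.$$
The marginals of $\hat\pi_\varepsilon^\tau$ are dominated by $F\circ T$ and $G\circ T$. On $\mathcal G_\tau$ these are at most $e^\delta F$ and $e^\delta G$. Thus $\sigma$ and $\sigma'$ are both subcouplings of $(F,G)$, and Step 1 bounds their defects by $3\delta+o(1)$. Lemma 4.2 yields
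$$\int_{\mathcal G_\tau}\Upsilon(\varphi,\psi)\,d\hat\pi_\varepsilon\le C\delta+o(1).\tag{4.4}$$

*Step 3: upper bounds on $\varphi$ and $\psi$.* Let
$$\mathcal Z:=\mathcal G_\tau\cap(K\times K)\cap\{N_\varepsilon\le M,\ t-s\ge\delta_0\}.$$
For $t>s$ we have $D\le\Gamma/(2(t-s))$. By Lemma 4.1(i), both $D(Tz,z')$ and $D(z,Tz')$ are at most $M'\varepsilon$ on $\mathcal Z$ for small $\varepsilon$, where $M'$ does not depend on $\varepsilon$ or $\delta$.

By (4.2), $e^{\varphi(z)}p_\varepsilon(z,z')\le e^{M'}p_\varepsilon(Tz,z')$ on $\mathcal Z$. Hence $\int_{\mathcal Z}e^\varphi\,d\hat\pi_\varepsilon\le e^{M'}$, and the same holds for $\psi$. Together with (4.1) and (4.4), this gives
$$\limsup_{\varepsilon\to0}\hat\pi_\varepsilon\big(\mathcal Z\cap\{|\varphi\oplus\psi|\ge\kappa\}\big)\le2e^{M'-L}+\frac{C\delta}{c(\kappa,L)}$$
for all $\kappa,L>0$.

By Step 1, we may remove $\mathcal G_\tau$ from the definition of $\mathcal Z$ on the left-hand side, which then no longer depends on $\delta$. Let $\delta\to0$, then $L\to\infty$, and finally enlarge $M$ and $K$. It follows that $\varphi\oplus\psi\to0$ in $\hat\pi_\varepsilon$-measure on $\{t-s\ge\delta_0\}$.

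By (4.3), the positive part of $\hat\pi_\varepsilon-\hat\pi^\tau_\varepsilon$ has vanishing mass on this set. Both measures give the set the same mass, so the claim follows. ∎

### 4.3 The local profile

For $\xi\in\mathbb R^n$, let $\Lambda^\xi_\varepsilon$ be the measure in the variables $(\eta,s,\eta',t)$ with density
$$h^n\,p_\varepsilon(\xi+h\eta,\,s,\ \xi+h\eta',\,t).$$
In these variables, $N_\varepsilon=D/\varepsilon+|\eta'-\eta|$. Let $\gamma^\xi_\varepsilon$ be the $(s,t)$-marginal of the restriction of $\Lambda^\xi_\varepsilon$ to $\{\eta\in[0,1]^n\}$. Put $\mu_\xi:=F(\xi,s)\,ds$ and $\nu_\xi:=G(\xi,t)\,dt$.

**Proposition 4.6.** *Let $\xi\in A$, and let $\varepsilon\to0$ along a sequence. Suppose the following hold for all $M\in\mathbb N$ and $\tau\in\mathbb Q^n$.*

*(B1) The two marginals of $\Lambda^\xi_\varepsilon$ converge to $d\eta\otimes\mu_\xi$ and $d\eta'\otimes\nu_\xi$ in total variation on $\{|\cdot|\le M\}\times\mathbb R$.*

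*(B2) On $\{|\eta|\le M,\ t-s\ge1/M\}$, the total variation distance between $\Lambda^\xi_\varepsilon$ and its translate by $(\tau,0,\tau,0)$ tends to zero.*

*(B3) For some nondecreasing function $\Psi\ge0$ with $\Psi(\infty)=\infty$, the quantities*
$$\mathcal E_\varepsilon(\xi):=\int\Psi(N_\varepsilon)\big(e^{-|\eta|}+e^{-|\eta'|}\big)\,d\Lambda^\xi_\varepsilon$$
*are bounded.*

*Then $(\mu_\xi,\nu_\xi)$ has a canonical coupling $\gamma^\xi$, and $\gamma_\varepsilon^\xi\to\gamma^\xi$ weakly.*

*Proof.* We drop $\xi$ from the notation where possible. By the uniqueness in Lemma 4.3, we may pass to subsequences.

*Step 1: an invariant limit.* By (B1) and (B3), the restrictions of $\Lambda_\varepsilon$ to $\{|\eta|\le M\}$ and to $\{|\eta'|\le M\}$ are asymptotically tight in $(\mathbb R^n\times I_\xi)^2$. A subsequence therefore converges vaguely to a measure $\Lambda$ with marginals $d\eta\otimes\mu_\xi$ and $d\eta'\otimes\nu_\xi$.

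We have $D\ge s-t$. On compact sets, Lemma 4.1(i) also gives
$$c\,|\eta'-\eta|^2\le\frac D\varepsilon\,\big(D+2(t-s)\big).$$
As $D/\varepsilon$ is locally tight by (B3), the measure $\Lambda$ is carried by $\{s<t\}\cup\{s=t,\ \eta=\eta'\}$.

By (B2), the part on $\{s<t\}$ is invariant under rational shifts of $(\eta,\eta')$ by $(\tau,\tau)$, and hence under all such shifts. The diagonal part is determined by its first marginal. That marginal is a difference of two invariant measures, so the diagonal part is invariant too.

Thus $\Lambda=d\eta\otimes\lambda(ds,dt,d\zeta)$ with $\zeta=\eta'-\eta$ and a finite measure $\lambda$. The $(s,t)$-marginal $\gamma$ of $\lambda$ belongs to $\Pi(\mu_\xi,\nu_\xi)$ and is carried by $\{s\le t\}$. Moreover, $\gamma_\varepsilon\to\gamma$ weakly.

*Step 2: the Gaussian profile.* By Lemma 4.1(i), locally uniformly on $\{s<t\}$ and wherever $D$ is defined,
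$$D/\varepsilon\longrightarrow\mathcal Q:=\tfrac12\langle\zeta,\Sigma(s,t)^{-1}\zeta\rangle.\tag{4.5}$$
Fix $r$ with $\gamma(s<r<t)>0$. By (4.2), $e^{D/\varepsilon}\Lambda_\varepsilon$ is a product measure. Vague limits of product measures are product measures. On $\{s<r<t\}$, we therefore have $e^{\mathcal Q}\Lambda=\alpha\otimes\beta$ for nonzero Radon measures $\alpha(d\eta,ds)$ and $\beta(d\eta',dt)$.

This product is invariant under simultaneous shifts. A shift by $\tau$ must then multiply $\alpha$ by some $c(\tau)>0$ and $\beta$ by $1/c(\tau)$. The function $c$ is continuous and multiplicative. Hence, for some $v\in\mathbb R^n$,
$$\alpha=e^{-v\cdot\eta}\,d\eta\,\bar\alpha(ds),\qquad\beta=e^{v\cdot\eta'}\,d\eta'\,\bar\beta(dt).$$
Integrating over $\zeta$, we obtain
$$\gamma=(2\pi)^{n/2}\sqrt{\det\Sigma(s,t)}\;e^{\frac12\langle v,\Sigma(s,t)v\rangle}\,\bar\alpha(ds)\,\bar\beta(dt)\qquad\text{on }\{s<r<t\}.$$
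By Lemma 4.1(ii), the prefactor is $(t-s)^{n/2}$ times a function of $s$ times a function of $t$. This proves condition (a) of Lemma 4.3.

*Step 3: no mass stays in place where the flux is positive.* Let $H(r)>0$. Note that $H(r)=\gamma(s<r<t)$. Choose open intervals $I_1<I_0<I_2$ with disjoint compact closures in $I_\xi$, such that $r\in I_0$ and $\gamma(I_1\times I_2)>0$. Let $S_i=B\times I_i$, where $B$ is an open ball so large that $\Lambda(S_1\times S_2)>0$.

By (4.5), $D/\varepsilon$ is bounded by some $M$ on $S_1\times S_0$ and on $S_0\times S_2$. Since $D\ge0$, the product form (4.2) gives
$$\Lambda_\varepsilon(Z\times Z')\,\Lambda_\varepsilon(S_1\times S_2)\le e^{2M}\,\Lambda_\varepsilon(Z\times S_2)\,\Lambda_\varepsilon(S_1\times Z')$$
for all Borel sets $Z,Z'\subset S_0$. On $S_0\times S_0$, the measure $\Lambda_\varepsilon$ is thus dominated by a fixed multiple of the product of its marginals.

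By (B1), $\Lambda$ is absolutely continuous on $S_0\times S_0$. Hence $\gamma$ has no diagonal mass over $I_0$. This proves condition (b), and Lemma 4.3 concludes the proof. ∎

### 4.4 Proof of Theorem 2.2

Fix a chart and any sequence $\varepsilon\to0$.

By Lemma 4.4 and the $L^1$-continuity of translations, the distances in (B1) tend to zero after integration over $\xi\in\mathbb R^n$. By Proposition 4.5 and Fubini's theorem, so do the distances in (B2). After passing to a subsequence, (B1) and (B2) hold for almost every $\xi$.

Lemma 4.4 also provides a function $\Psi$ as in (B3) for which $\int\Psi(N_\varepsilon)\,d\hat\pi_\varepsilon$ is bounded along the sequence. By Fubini's theorem,
$$\sup_\varepsilon\int\mathcal E_\varepsilon(\xi)\,d\xi<\infty.\tag{4.6}$$

Fatou's lemma gives $\liminf\mathcal E_\varepsilon(\xi)<\infty$ for almost every $\xi\in A$. For such $\xi$, we apply Proposition 4.6 along the indices with $\mathcal E_\varepsilon(\xi)\le\liminf\mathcal E_\varepsilon(\xi)+1$. This shows that $\gamma^\xi$ exists and is measurable in $\xi$.

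Let ${\rm dist}$ metrize weak convergence. For every $M$, the same proposition gives
$$\mathbf 1_{\{\mathcal E_\varepsilon(\xi)\le M\}}\,{\rm dist}(\gamma^\xi_\varepsilon,\gamma^\xi)\longrightarrow0\qquad\text{for a.e. }\xi\in A.$$
By (4.6), the set $\{\mathcal E_\varepsilon>M\}$ has measure $O(1/M)$ uniformly in $\varepsilon$. Hence $\gamma_\varepsilon^\xi\to\gamma^\xi$ in measure on $A$.

The masses $\gamma^\xi_\varepsilon(\mathbb R^2)$ converge in $L^1(\mathbb R^n)$ to $\mu_\xi(\mathbb R)$, which vanishes outside $A$. It follows that
$$d\xi\,\gamma^\xi_\varepsilon(ds,dt)\longrightarrow\mathbf 1_A(\xi)\,d\xi\,\gamma^\xi(ds,dt)\qquad\text{weakly.}$$
The left-hand side is the $(\xi,s,t)$-marginal of $\hat\pi_\varepsilon$, averaged over shifts of $\xi$ of size $O(h)$. Moreover, $\xi'-\xi\to0$ in $\hat\pi_\varepsilon$-measure. Consequently, $\pi_\varepsilon|_{E\times E}$ converges to the image of $\mathbf 1_A\,d\xi\,\gamma^\xi$ under $(\xi,s,t)\mapsto(\Phi(\xi,s),\Phi(\xi,t))$.

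In the chart, $\theta$ is $\mu_\xi(\mathbb R)\,d\xi$, and the normalization of $\gamma^\xi$ is the canonical coupling $\gamma_R$. The limit is therefore $\pi^*|_{E\times E}$. It does not depend on the sequence.

Finally, every cluster point of $\pi_\varepsilon$ is optimal. It thus keeps each chart invariant and is the identity outside $\mathcal T$. By the above, it equals $\pi^*$. ∎

## 5 Second-order expansion

Define the reference measure
$$Q_\varepsilon:=(2\pi\varepsilon)^{-n/2}e^{-D/\varepsilon}\,\mu\otimes\nu .$$
With $L_\varepsilon:=\log(d\pi_\varepsilon/dQ_\varepsilon)$, definition (1.3) becomes
$$\mathcal F_\varepsilon=\min_{\pi\in\Pi(\mu,\nu)}{\rm KL}(\pi|Q_\varepsilon)=\int L_\varepsilon\,d\pi_\varepsilon.$$

### 5.1 Auxiliary lemmas

We use the two weights
$$w(x,y):=\frac{\max(1,|x-y|^{-1})}{(1+|x|+|y|)^{2d}},\qquad\ell(x,y):=1+\log_+\frac1{|x-y|}+\log(1+|x|+|y|).$$

**Lemma 5.1.** *We have $\varepsilon^{-n/2}\iint w\,e^{-D/\varepsilon}\,dx\,dy\le C$.*

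*Proof.* Write $x=z-re/2$ and $y=z+re/2$ with $|e|=1$, so that $dx\,dy=r^n\,dz\,dr\,de$. Let $(x',y')$ correspond to the same $z,r$ and another direction $e'$. Since $D(x,y')+D(x',y)\ge0$,
$$D(x,y)+D(x',y')\ge r\,(2-|e+e'|)\ge r|e-e'|^2/4.$$
Choosing $e'$ to minimize $D$, we find $D(x,y)\ge r|e-e'|^2/8$. Hence $\int e^{-D/\varepsilon}\,de\le C(\varepsilon/r)^{n/2}$.

What remains is a multiple of $\iint r^{n/2}\max(1,1/r)(1+|z|+r)^{-2d}\,dz\,dr$. This integral is finite because $d\ge2$. ∎

**Lemma 5.2 (Quantization along rays).** *Let $\lambda$ be a subcoupling of $(\mu,\nu)$ of mass $m$, carried by $\{D=0\}$, with $\int\ell\,d\lambda<\infty$. There is a measure $\sigma$ with the same marginals as $\lambda$ such that*
$${\rm KL}(\sigma|Q_\varepsilon)\le C\int\ell\,d\lambda+m\log\frac1m .$$

*Proof.* We say that a pair $(x,y)$ with $D(x,y)=0$ and $x\neq y$ has class $j\ge1$ if
$$2^{j-1}\le\max(1,|x-y|^{-1},|x|,|y|)<2^j=:N.$$
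Then $j\le C\ell(x,y)$. Split class $j$ into at most $CN^{4d}$ groups, in each of which $x$ and $y$ range over sets of diameter at most $1/(10N)$.

In each group, let $\mathcal H$ be the perpendicular bisector of one pair. Every segment of the group crosses $\mathcal H$ at a point $\xi$ with $|\xi|\le N$, at distance at least $1/(4N)$ from both ends. By (6.1) below, the direction of the segment is a $CN$-Lipschitz function of $\xi$.

Subdivide each group into cells by partitioning $\mathcal H$ into cubes of diameter $hN^{-3}$. Class $j$ then has $N_j\le2^{Cj}h^{-n}$ cells.

Let $(x,y)$ and $(x',y')$ lie in the same cell, and let $e$ be the direction of $y-x$. The points $x',y'$ are within distance $Ch/N$ of the line through $x$ and $y$. Also, $e\cdot(y'-x)$ and $e\cdot(y-x')$ are at least $1/(2N)$. Thus
$$|y'-x|+|y-x'|\le e\cdot(y'-x)+e\cdot(y-x')+C\varepsilon\le|y-x|+|y'-x'|+C\varepsilon,$$
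which means that $D(x,y')+D(x',y)\le C\varepsilon$.

For a cell $c$ of mass $m_c>0$, let $a_c\mu$ and $b_c\nu$ be the marginals of $\lambda|_c$. Define
$$\sigma:=\sum_c\frac{(a_c\mu)\otimes(b_c\nu)}{m_c}.$$
This measure has the same marginals as $\lambda$, and $\int D\,d\sigma\le C\varepsilon m$.

Since $\sum_ca_c(x)b_c(y)\le1$, convexity of $t\log t$ gives ${\rm KL}(\sigma|\mu\otimes\nu)\le\sum_cm_c\log(1/m_c)$. Apply Jensen's inequality with the weight $2^{-j}/N_j$ on each cell of class $j$. This yields
$$\sum_cm_c\log\frac1{m_c}\le m\,\frac n2\log\frac1\varepsilon+C\int\ell\,d\lambda+m\log\frac1m.$$
The first term cancels against the normalization of $Q_\varepsilon$. ∎

### 5.2 Lower bound

Lemma 5.1 gives $\int e^{-L_\varepsilon}\frac w{f(x)g(y)}\,d\pi_\varepsilon\le C$. Consequently,
$$L_\varepsilon\ge\log_+\frac1{|x-y|}-Z_\varepsilon,\tag{5.1}$$
where
$$Z_\varepsilon:=\log_+\frac{e^{-L_\varepsilon}w}{f(x)g(y)}+\log_+f(x)+\log_+g(y)+2d\log(1+|x|+|y|).$$
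By (A1) and (A2), the variables $Z_\varepsilon$ are uniformly integrable under the measures $\pi_\varepsilon$.

By (5.1) and Theorem 2.2, $\liminf\mathcal F_\varepsilon<\infty$ implies $\int\log_+\frac1{|x-y|}\,d\pi^*<\infty$. This proves that $\mathcal F_\varepsilon\to+\infty$ when (A3) fails.

From now on, assume (A3). Lemma 5.2, applied to the plan in (A3), shows that $\mathcal F_\varepsilon$ is bounded above. Hence $\int\ell\,d\pi^*<\infty$. In particular, $\pi^*$ has no diagonal part. It is carried by the charts, and in each chart it has a density $q(\xi,s,t)$ on $\{s<t\}$.

Let $Q_0$ be the measure on $\{\xi'=\xi,\ s<t\}$ with density $\sqrt{\det\Sigma(\xi,s,t)}\,F(\xi,s)G(\xi,t)$. Writing $\bar m=\mu_\xi(\mathbb R)$, we have
$$q=\bar m\,q_R,\qquad F=fJ=\bar m\,f_R,\qquad G=gJ=\bar m\,g_R.$$
Lemma 4.1(ii) then shows that $d\pi^*/dQ_0=\Theta$.

Let $K\subset\Omega$ be a compact set on which $F$ and $G$ are bounded. We claim that
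$$Q_\varepsilon|_{K\times K}\longrightarrow Q_0|_{K\times K}\qquad\text{weakly.}\tag{5.2}$$
To see this, substitute $\xi'=\xi+h\zeta$. By Lemma 4.1(i), $e^{-D/\varepsilon}\le e^{-c|\zeta|^2}$ on $K\times K$. The factor $e^{-D/\varepsilon}$ converges to $e^{-\mathcal Q}$ for $s<t$, as in (4.5), and to zero for $s>t$. Dominated convergence and the $L^1$-continuity of translations of $G\mathbf 1_K$ prove (5.2).

The same argument applies with Lebesgue measure in place of $\mu$ and $\nu$. Together with Lemma 5.1, it gives $\int\frac w{\Theta f(x)g(y)}\,d\pi^*\le C$. As in (5.1), the negative part of $\log\Theta$ is therefore $\pi^*$-integrable.

By Theorem 2.2, (5.2) and the joint lower semicontinuity of relative entropy,
$$\liminf_{\varepsilon\to0}\int_{K\times K}L_\varepsilon\,d\pi_\varepsilon\ge\int_{K\times K}\log\Theta\,d\pi^*.$$
We sum this over finitely many charts. For suitable charts and compact sets, the complement has arbitrarily small $\pi_\varepsilon$-mass as $\varepsilon\to0$. By (5.1) and uniform integrability, its negative contribution is arbitrarily small. Hence
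$$\liminf_{\varepsilon\to0}\mathcal F_\varepsilon\ge\int\log\Theta\,d\pi^*.$$
As $\mathcal F_\varepsilon$ is bounded above, this also shows that $\log\Theta\in L^1(\pi^*)$.

### 5.3 Upper bound

We follow the subcoupling and completion scheme of [4], applied to the labels for each fixed $(s,t)$.

In finitely many charts, choose compact subsets of $\{(\xi,s,t):s,t\in I_\xi,\ s<t\}$ on which $q$, $F(\xi,s)$ and $G(\xi,t)$ are continuous and positive. Denote their union by $S$. By Lusin's theorem, such sets exhaust $\pi^*$.

Fix $M<\infty$, and let $\mathcal N_\Sigma$ denote the centered Gaussian density with covariance $\Sigma$. In each chart, set
$$\kappa_{s,t}(\xi,\xi'):=(q\mathbf 1_S)(\xi,s,t)\;\mathcal N_{\varepsilon\Sigma(\xi,s,t)}(\xi'-\xi)\;\mathbf 1_{\{|\xi'-\xi|\le Mh\}}.$$
Let $\pi_{\rm lead}$ have density $\min\{\kappa_{s,t}(\xi,\xi'),\kappa_{s,t}(\xi',\xi)\}$ at the point $(\xi,s,\xi',t)$.

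Integrating this density over $\xi'$ gives a function $q_\varepsilon(\xi,s,t)\le q\mathbf 1_S$. By symmetry, integrating over $\xi$ gives the same function of $(\xi',s,t)$. Thus $\pi_{\rm lead}$ has exactly the same marginals as the measure on rays with density $q_\varepsilon$.

Let $\lambda_\varepsilon$ be $\pi^*$ minus that measure. It is nonnegative and carried by $\{D=0\}$. Let $m_\varepsilon$ be its mass, and let $\pi_{\rm rem}$ be the measure that Lemma 5.2 associates with it. Then
$$\pi_{\rm lead}+\pi_{\rm rem}\in\Pi(\mu,\nu).$$

Where the density of $\pi_{\rm lead}$ is positive, both $(\xi,s,t)$ and $(\xi',s,t)$ lie in $S$. Uniform continuity on $S$ and Lemma 4.1(i) give
$$\frac{d\pi_{\rm lead}}{dQ_\varepsilon}=(1+o(1))\,\Theta(\xi,s,t)$$
uniformly on that set. Put $\omega:=\mathbf 1_S\int_{|\zeta|\le M}\mathcal N_\Sigma(\zeta)\,d\zeta$. By the $L^1$-continuity of translations, $q_\varepsilon\to\omega q$ in $L^1$. Consequently,
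$${\rm KL}(\pi_{\rm lead}|Q_\varepsilon)\to\int\omega\log\Theta\,d\pi^*,\qquad\int\ell\,d\lambda_\varepsilon\to\int(1-\omega)\,\ell\,d\pi^*,$$
and $m_\varepsilon\to m:=\int(1-\omega)\,d\pi^*$.

Let $\mathfrak h(m)=-m\log m-(1-m)\log(1-m)$. The log-sum inequality gives
$$\mathcal F_\varepsilon\le{\rm KL}(\pi_{\rm lead}|Q_\varepsilon)+{\rm KL}(\pi_{\rm rem}|Q_\varepsilon)+\mathfrak h(m_\varepsilon).$$
With Lemma 5.2, we obtain
$$\limsup_{\varepsilon\to0}\mathcal F_\varepsilon\le\int\omega\log\Theta\,d\pi^*+C\int(1-\omega)\,\ell\,d\pi^*+2\,\mathfrak h(m).$$
Let $M\to\infty$, and then let $S$ exhaust $\pi^*$. Since $\ell$ and $\log\Theta$ are $\pi^*$-integrable, the right-hand side tends to $\int\log\Theta\,d\pi^*$. This completes the proof of Theorem 2.4. ∎

## 6 Omitted proofs

**Proof of Lemma 4.1.** *Step 1: regularity in the interior of rays.* Let $\mathcal T_\delta$ be the closed set of points $x$ such that $u(x+\delta e)-u(x-\delta e)=2\delta$ for some unit vector $e=e(x)$. Then $\mathcal T=\bigcup_{\delta>0}\mathcal T_\delta$. For $x,x'\in\mathcal T_\delta$ and $y\in\mathbb R^d$,
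$$|u(y)-u(x)-e(x)\cdot(y-x)|\le\frac{|y-x|^2}{2\delta},\qquad|e(x)-e(x')|\le\frac3\delta\,|x-x'|.\tag{6.1}$$
The first bound follows by comparing $u$ with the two cones having vertices at $x\pm\delta e$. The second follows by applying the first to $(x,x')$, $(x,y)$ and $(x',y)$, with $|y-x'|=|x-x'|$.

In particular, $e=\nabla u$ on $\mathcal T$. Hence rays are disjoint, and a point $y$ with $|u(y)-u(x)|=|y-x|$ lies in the closure of the ray through $x\in\mathcal T$.

By (6.1) and Whitney's extension theorem [18, Chapter VI, Theorem 4], on each compact subset of $\mathcal T_\delta$ the pair $(u,e)$ agrees with $(\tilde u,\nabla\tilde u)$ for some $\tilde u\in C^{1,1}(\mathbb R^d)$.

*Step 2: cross-sections.* For $k\in\mathbb N$, $1\le j\le d$ and $a\in\mathbb Q$, consider the compact set
$$\{\xi\in\mathcal T_{1/k}:\ |\xi|\le k,\ \xi_j=a,\ |e_j(\xi)|\ge1/k\}.$$
Every ray meets one of these sets, and it meets each of them at most once. Identify the hyperplane $\{\xi_j=a\}$ with $\mathbb R^n$, and put
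$$\Phi(\xi,t):=\xi+(t-u(\xi))\,e(\xi).$$
Let $I_\xi$ be the range of $u$ on the ray through $\xi$. Its endpoints are semicontinuous in $\xi$, and the union of the rays through a cross-section is $\sigma$-compact. By removing the rays already met by earlier cross-sections, we obtain disjoint Borel families of rays.

Through $\tilde u$, the map $\Phi$ extends to a locally Lipschitz map on $\mathbb R^n\times\mathbb R$. It therefore preserves null sets. Hence the endpoints of rays form a null set, and we may discard null sets of labels.

By Lusin's theorem, we first split the labels into compact sets on which the endpoints of $I_\xi$ are continuous as maps into $[-\infty,\infty]$. We keep only the density points of these sets at which the restriction of $\nabla\tilde u$ to the hyperplane is differentiable and the tangential Hessian is symmetric. We denote the derivative by $\nabla e$.

By the theorems of Lusin and Egorov, we split once more into compact sets $A$ on which $\nabla e$ is continuous and the differentiability is uniform. These sets define the charts.

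*Step 3: expansion.* Let $\zeta=\xi'-\xi$, $e=e(\xi)$ and $e'=e(\xi')$. Put $b_t:=\Phi(\xi',t)-\Phi(\xi,t)$ for $t\in\mathbb R$. Using $b_t-b_s=(t-s)(e'-e)$, we find
$$\Gamma=b_s\cdot b_t+(t-s)(e+e')\cdot b_t,$$
$$(e+e')\cdot b_t=(e+e')\cdot\zeta-(1+e\cdot e')\big(u(\xi')-u(\xi)\big).$$
Uniform differentiability gives $u(\xi')-u(\xi)=\frac12(e+e')\cdot\zeta+o(|\zeta|^2)$. Also, $1+e\cdot e'=2-O(|\zeta|^2)$. Hence $(e+e')\cdot b_t=o(|\zeta|^2)$.

Let $M:\mathbb R^n\to e^\perp$ be the orthogonal projection from the hyperplane, which is invertible by transversality. Since $|e|=1$ on the cross-section and $\xi$ is a density point, $\nabla e$ takes values in $e^\perp$. The matrix $M^\top\nabla e$ is the tangential Hessian of $\tilde u$. Therefore $B:=(\nabla e)M^{-1}$ is symmetric on $e^\perp$.

With $\bar t=t-u(\xi)$, we have $b_t=(I+\bar tB)M\zeta+o(|\zeta|)$. It follows that
$$\Gamma=\langle\zeta,P\zeta\rangle+o(|\zeta|^2),\qquad P:=M^\top(I+\bar sB)(I+\bar tB)M.$$

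As $u$ is $1$-Lipschitz, $\Gamma\ge0$ whenever $s\in I_\xi$ and $t\in I_{\xi'}$. Letting $\xi'\to\xi$ within the larger set of which $\xi$ is a density point, we get $P\ge0$ for $s,t\in I_\xi$. Taking $\bar s=0$ shows that $I+\bar tB\ge0$ for all $t\in I_\xi$. This interval is open and contains $u(\xi)$, so in fact $I+\bar tB>0$ there. Thus $P>0$, and the expansion in (i) follows.

The lower bound in (i) follows by compactness, because $\Gamma=0$ forces $\xi'=\xi$.

Finally, $J(\xi,t)=|\det M|\det(I+\bar tB)$. Diagonalizing $B$ gives
$$\Sigma(\xi,s,t)=M^{-1}\Big(\int_{\bar s}^{\bar t}(I+rB)^{-2}\,dr\Big)M^{-\top}.$$
These two formulas prove (ii). ∎

**Proof of Lemma 4.3.** Two canonical couplings differ by a factor $e^{\varphi\oplus\psi}$ with real-valued $\varphi,\psi$. Lemma 4.2 with zero defects shows that they coincide.

Now let $\gamma$ satisfy (a) and (b). Write $O_r=\{s<r<t\}$, so that $H(r)=\gamma(O_r)$. Off the diagonal, $\gamma$ is carried by the squares $L\times L$, because its marginals have no atoms. By (b), its diagonal part is then the identity coupling of $m|_{\{H=0\}}$.

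Fix a component $L$. For $r\in L$, write $(t-s)^{-n/2}\gamma=\alpha_r\otimes\beta_r$ on $O_r$. Each $r\in L$ has a neighborhood $(r^-,r^+)$ with $\gamma(s<r^-,\ t>r^+)>0$. We can therefore choose an increasing sequence $(r_j)_{j\in\mathbb Z}$ in $L$, tending to its two ends, with $\gamma(O_{r_j}\cap O_{r_{j+1}})>0$ for all $j$.

Two product measures that agree and are nonzero on a rectangle have proportional factors there. After successive rescalings, the $\alpha_{r_j}$ are thus restrictions of a single measure $\alpha$ on $L$, and the $\beta_{r_j}$ are restrictions of a single measure $\beta$.

For $r\in(r_j,r_{j+1})$, the products $\alpha_r\otimes\beta_r$ and $\alpha\otimes\beta$ agree on $\{s<r_j,\ t>r\}$ and on $\{s<r,\ t>r_{j+1}\}$. They are nonzero on the intersection of these rectangles, so they agree on all of $O_r$. Consequently,
$$\gamma=(t-s)_+^{n/2}\,\alpha\otimes\beta\qquad\text{on }L\times L.$$

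The first marginal gives $m|_L=\big(\int(t-s)_+^{n/2}\beta(dt)\big)\,\alpha(ds)$. The integral is positive for each $s\in L$ because $\gamma(O_s)>0$, and it is finite $\alpha$-a.e. Hence $\alpha=a\,m|_L$ with $0<a<\infty$. The same argument gives $\beta=b\,m'|_L$ with $0<b<\infty$, so $\gamma$ is canonical. ∎

## References

[1] S. Aryan and P. Ghosal. Entropic selection principle for Monge's optimal transport. Preprint, 2025.

[2] E. Bernton, P. Ghosal, and M. Nutz. Entropic optimal transport: geometry and large deviations. *Duke Math. J.* 171, 2022.

[3] L. A. Caffarelli, M. Feldman, and R. J. McCann. Constructing optimal maps for Monge's transport problem as a limit of strictly convex costs. *J. Amer. Math. Soc.* 15, 2002.

[4] C. Cardoso-Perelló, A. González-Sanz, and M. Nutz. Sharp asymptotics for regularized optimal transport. arXiv:2607.18191, 2026.

[5] G. Carlier, V. Duval, G. Peyré, and B. Schmitzer. Convergence of entropic schemes for optimal transport and gradient flows. *SIAM J. Math. Anal.* 49, 2017.

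[6] G. Carlier, P. Pegon, and L. Tamanini. Convergence rate of general entropic optimal transport costs. *Calc. Var. Partial Differential Equations* 62, 2023.

[7] R. Cominetti and J. San Martín. Asymptotic analysis of the exponential penalty trajectory in linear programming. *Math. Programming* 67, 1994.

[8] S. Di Marino and J. Louet. The entropic regularization of the Monge problem on the real line. *SIAM J. Math. Anal.* 50, 2018.

[9] S. Eckstein and M. Nutz. Convergence rates for regularized optimal transport via quantization. *Math. Oper. Res.* 49, 2024.

[10] H. G. Kellerer. Order conditioned independence of real random variables. *Math. Ann.* 273, 1986.

[11] C. Léonard. From the Schrödinger problem to the Monge–Kantorovich problem. *J. Funct. Anal.* 262, 2012.

[12] A. Ley. Entropic selection for optimal transport on the line with distance cost. Preprint, 2025.

[13] H. Malamut and M. Sylvestre. Convergence rates of the regularized optimal transport: disentangling suboptimality and entropy. Preprint, 2023.

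[14] L. Nenna, B. Pass, P. Pegon, and L. Tocquec. First-order $\Gamma$-expansion for entropic optimal transport with non-degenerate costs. arXiv:2610.10257, 2026.

[15] M. Nutz. *Introduction to Entropic Optimal Transport.* Lecture notes, Columbia University, 2021.

[16] M. Nutz and C. Zhong. Entropic regularization of Monge's problem. arXiv:2604.21578, 2026.

[17] F. Santambrogio. *Optimal Transport for Applied Mathematicians.* Birkhäuser, 2015.

[18] E. M. Stein. *Singular Integrals and Differentiability Properties of Functions.* Princeton University Press, 1970.
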